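\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\e}{\epsilon}
\newcommand{\uD}{\underline D}
\newcommand{\uL}{\underline L}
\newcommand{\cH}{\mathcal H}
\newcommand{\vt}{\vartheta}

\begin{document}
\title{Finite time breakdown of perturbed FLRW fluids with positive cosmological constant and $\frac23\le c_s^2<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Einstein--Euler system with a positive cosmological constant and equation of state $p=K\rho$. For every $K\in[\frac23,1)$ we construct smooth irrotational data on $\mathbb T^3$, arbitrarily close to FLRW in $C^\infty$, whose maximal developments are future timelike geodesically incomplete. The fluid cavitates: along one flow line, in finite proper time, the density tends to zero and the expansion tends to infinity. The proof is based on an invariant region for the fluid variables and their derivatives along sound rays, which remains valid at arbitrarily large amplitudes.
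\end{abstract}

\section{Introduction}

This paper deals with the future of perturbed FLRW solutions to the Einstein--Euler system
\begin{equation}\label{EE}
{\bf Ric}_{\mu\nu}-\tfrac12{\bf R}{\bf g}_{\mu\nu}+\Lambda{\bf g}_{\mu\nu}=(1+K)\rho\,U_\mu U_\nu+K\rho\,{\bf g}_{\mu\nu},\qquad {\bf g}(U,U)=-1,\quad\rho>0,
\end{equation}
where $\Lambda>0$ and $K=c_s^2$ is constant. Smooth data satisfying the constraints have a unique maximal globally hyperbolic development, which depends continuously on the data on compact regions \cite{CB,CBG}. We show that for $\frac23\le K<1$ the accelerated expansion does not prevent arbitrarily small perturbations from becoming singular in finite time.

For $0\le K\le\frac13$, small perturbations of FLRW are future geodesically complete. This is due to Rodnianski--Speck \cite{RS}, Speck \cite{Sp}, Had\v zi\'c--Speck \cite{HS} and L\"ubbe--Valiente Kroon \cite{LV}. For $K>\frac13$, Rendall \cite{Ren} predicted that the density contrast can blow up at future infinity. Numerical evidence was given in \cite{MO,BMO,Ma}. Oliynyk \cite{Ol} confirmed the prediction for plane symmetric fluids on a fixed de Sitter background, in a restricted range of $K$, and proved that small plane symmetric perturbations are global there for $K<\frac34$. Certain tilted homogeneous solutions of the coupled equations are stable beyond $K=\frac13$, by the work of Fournodavlos--Marshall--Oliynyk \cite{FMO,FMO2}. In all these results the solutions exist for all future time.

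The closest earlier work is that of Fournodavlos \cite{F} on the limiting case $K=1$. An irrotational fluid is then a massless scalar field. He proved that the field is global near FLRW, but that its gradient in general ceases to be timelike, so that the fluid breaks down. He also raised the possibility of a similar breakdown for $K$ slightly less than $1$. We prove it on the whole interval $[\frac23,1)$. For these values the fluid equations are quasilinear, and there is no global solution from which the breakdown could be read off.

\subsection{The FLRW model}

We rescale so that $\Lambda=3$. The expanding FLRW solutions on $\mathbb T^3$ are
\begin{equation}\label{FLRW}
{\bf g}=-dt^2+\mathfrak a^2(t)\sum_{i=1}^3(dx^i)^2,\qquad U=\partial_t,\qquad \dot{\mathfrak a}/\mathfrak a=\sqrt{1+\rho/3},\qquad \rho\,\mathfrak a^{3(1+K)}=\text{const}.
\end{equation}
At late times $\rho$ is small and the slices contain large Euclidean balls.

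\subsection{Our approach to the dynamical problem}

We perturb a late slice inside a ball, in spherical symmetry, and use Painlev\'e--Gullstrand coordinates (cf. \cite{LL}):
\begin{equation}\label{PG}
{\bf g}=-\ell^2dt^2+(dR-\ell\cH R\,dt)^2+R^2d\Omega^2,\qquad \cH^2=1+\bar\rho/3,\qquad \ell|_{R=0}=1.
\end{equation}
Here $\bar\rho$ is the mean density associated with the Misner--Sharp mass. We write $\theta$ for the outward rapidity of $U$ relative to the slices and $\Gamma$ for the centre $\{R=0\}$.

The Euler equations, linearized on de Sitter space, have the solution $\theta=Re^{(3K-2)t}$. It grows for $K>\frac23$ and is neutral for $K=\frac23$. We show that a nonlinear version of this mode is a lower barrier for the true solution, even after it is multiplied by a small negative power of the rescaled density. This extra factor forces blow-up on $\Gamma$.

Sound waves lose a derivative when they focus at the centre. For this reason the main barrier is imposed on a second derivative $W$ of the fluid variables, which we propagate along incoming sound rays. Lower order quantities are recovered along outgoing rays. This division of roles follows Christodoulou's treatment of the scalar field \cite{Ch}. Invariant regions for first derivatives of supersonic radial flows, away from the centre, appear in \cite{CEHS}.

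\subsection{The main results}

\begin{theorem}\label{thm:main}
Let $\frac23\le K<1$. Fix a solution \eqref{FLRW} and one of its homogeneous slices. There are smooth irrotational data $\mathcal D_\alpha$ for \eqref{EE} on $\mathbb T^3$, satisfying the constraints and converging in $C^\infty$ to the data of that slice as $\alpha\to0^+$, with the following property. The maximal development of $\mathcal D_\alpha$ contains a future inextendible timelike geodesic of finite length. It is a flow line of the fluid, and at its future end
\begin{equation}\label{cav}
\rho\to0,\qquad \operatorname{div}U\to+\infty.
\end{equation}
\end{theorem}

This follows from a local statement. Put $\kappa=(1+K)/(2\sqrt K)$.

\begin{theorem}\label{thm:loc}
Let $\frac23\le K<1$. There is $\gamma=\gamma(K)>0$ such that the following holds for all sufficiently small $\rho_0,\alpha>0$. Consider the data
\begin{equation}\label{data}
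\rho=\rho_0,\qquad\kappa\theta=2\alpha R
\end{equation}
on $\{t=0,R\le1\}$, and their maximal smooth solution of the form \eqref{PG} on $[0,T)\times\{R\le1\}$. Then
\begin{equation}\label{life}
\int_0^Te^{(3K-2)t}dt\le\frac1{\gamma\alpha},
\end{equation}
and \eqref{cav} holds along $\Gamma$ as $t\to T$. Moreover, $\rho\le2\rho_0e^{-4t}$ everywhere, and $\theta,\log\rho$ are bounded in $C^1$ on $\{R\ge R_1\}$ for each $R_1>0$.
\end{theorem}

\begin{remark}
The proof uses \eqref{data} only to verify the strict inequalities \eqref{boot} initially. Cavitation therefore persists under small spherically symmetric changes of $\rho$ and $\theta$. We make no claim about its stability without symmetry, or about the range $\frac13<K<\frac23$, where the above mode decays.
\end{remark}

\subsection{Outline of the paper}

Section \ref{sec:setup} derives the equations along sound rays. Section \ref{sec:boot} defines the invariant region and Section \ref{sec:est} proves its invariance. The theorems are proved in Section \ref{sec:blow}. Appendix \ref{app:poly} verifies a polynomial inequality and Appendix \ref{app:wp} treats local existence and continuation.

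\subsection{Notation}

We set
\[
c=\sqrt K,\qquad \e=\frac{1-K}{1+K}\in(0,\tfrac15],\qquad\beta=\frac{3K-1}2=\frac{1-2\e}{1+\e}\in[\tfrac12,1).
\]
The positive constants $C$ (large) and $c_0$ (small) may change from line to line. They depend only on $K$, except in Section \ref{sec:blow} and Appendix \ref{app:wp}. Decimal numbers are exact.

\section{Setting up the perturbed problem}\label{sec:setup}

\subsection{The reduced Einstein equations}

In the gauge \eqref{PG}, with $j=(1+K)\rho\sinh\theta\cosh\theta$, the metric is determined by
\begin{equation}\label{constr}
R\partial_R\bar\rho=3(e-\bar\rho),\qquad e=\rho(\cosh^2\theta+K\sinh^2\theta)+\cH Rj,\qquad\partial_R\log\ell=-\frac j{2\cH}.
\end{equation}
The slices are flat, with principal expansions $\cH$, $\cH$ and $\partial_R(R\cH)-\frac12Rj$. These formulas solve the constraints.

Let $X$ be the outward radial unit vector orthogonal to $U$. Define $a,h,H,G,\Delta$ by
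\[
\nabla_UU=aX,\qquad\nabla_XU=hX,\qquad H=UR/R,\qquad G=XR/R,\qquad\Delta=\rho-\bar\rho.
\]
Then $[U,X]=aU-hX$, and \eqref{EE} gives the Misner--Sharp equations
\begin{equation}\label{MS}
\begin{aligned}
UH&=\cH^2+aG-H^2-\tfrac12(\bar\rho+K\rho),& XH&=(h-H)G,\\
XG&=-\cH^2+hH-G^2-\tfrac12\Delta,& UG&=(a-G)H,\\
U\rho&=-(1+K)\rho(h+2H),& KX\rho&=-(1+K)\rho a,\\
U\bar\rho&=-3H(K\rho+\bar\rho),& X\bar\rho&=3G\Delta,\\
Uh-Xa&=\cH^2+a^2-h^2-\tfrac12(1+K)\rho.
\end{aligned}
\end{equation}

\subsection{The normalized variables}

Set
\[
x=\cH R/c,\quad\vt=\kappa\theta,\quad k=\cosh\theta+\kappa\sinh\theta,\quad w=\kappa k^{-1}\sinh\theta,\quad\tau=k^{-2}=1-2w+\e^2w^2.
\]
Thus $dw/d\vt=\tau$, $d\log k/d\vt=1-\e^2w$ and $R(G\pm H)=e^{\pm\theta}(1\pm cx)$. If $\theta\ge0$, then $0\le w<\kappa/(1+\kappa)<0.506$. We abbreviate
\begin{gather*}
\xi=\beta x,\qquad y=\beta x^2,\qquad\Upsilon=\xi^2+y,\qquad n=1+\xi,\qquad\bar n=1-\xi,\\
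A=1+\e w,\qquad P=1-\e w,\qquad\bar A=1-(2+\e)w,\qquad\bar P=1-(2-\e)w=\tau+\e wP.
\end{gather*}
The outgoing and incoming sound rays are generated by $L=U+cX$ and $\uL=U-cX$. We use
\[
D=\frac R{ck}L,\qquad\uD=\frac R{ck}\uL,
\]
for which
\begin{equation}\label{DR}
D\log R=A+xP,\qquad\uD\log R=x\bar P-\bar A,\qquad Dt=\frac{xP}{\ell\cH},\qquad\uD t=\frac{x\bar P}{\ell\cH}.
\end{equation}
The first derivatives of the fluid are described by
\begin{equation}\label{um}
u=-\tfrac12D\log\rho-\bar nw-(\xi+2x)P,\qquad m=-\tfrac12\uD\log\rho-nw-(\xi+2x)\bar P.
\end{equation}
We also write $\mathsf p=u-\bar nw$, $\mathsf q=m-nw$, $\delta=\e u$ and $z=n-\delta$. The second order unknown is
\begin{gather*}
W=Du+\Phi,\\
\Phi=(2-\xi)u-2u^2+\e\big[u^2(4u-3-2w)+(1+2\xi)uw-w^2\big]-\e^2uw\,\mathsf p.
\end{gather*}
The variables $w,u,m,W,\Delta$ all vanish on every solution \eqref{FLRW}. From \eqref{MS} we obtain
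\begin{equation}\label{DH}
\begin{aligned}
2\cH^2D\log\cH&=\Delta(A+xP)-\rho[2w+(1+K)x(1-w)],\\
2\cH^2\uD\log\cH&=\Delta(x\bar P-\bar A)-\rho[2w+(1+K)x(1-w)],\\
D\Delta&=-3(A+xP)\Delta-2\rho u+[4-(1+3K)x]\rho w.
\end{aligned}
\end{equation}

\subsection{The resulting equations along sound rays}

We write $\equiv$ for equality up to an error of the form
\begin{equation}\label{class}
x\Delta F_1+xw\rho F_2+x^2\rho F_3,
\end{equation}
where the $F_i$ are polynomial in $u$ and affine in $(m,W)$, with coefficients smooth in $(w,x,\bar\rho)$ for $0\le w\le\kappa/(1+\kappa)$ and $x,\bar\rho\ge0$.

\begin{lemma}\label{lem:first}
Let $N=-\e u^2+2(1+\e)uw-2w-\e w^2+\xi uP+\xi^2w+yPw$ and $\nu=(2-\e^2w)\mathsf p-A$. Then
\begin{gather}
D\vt\equiv\mathsf p,\qquad\uD\vt\equiv-\mathsf q,\qquad\uD u\equiv N+\e wz\,\mathsf q,\label{first}\\
D\mathsf q\equiv-(\nu+\e\mathsf q+\bar P-\xi\bar A)\mathsf q-(P+\xi A)\mathsf p+2(1-y)w(1-w),\label{Dq}\\
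[\uD,D]\equiv(\nu+\e\mathsf q)\uD-(\e\mathsf p+\e^2w\mathsf q+\bar A)D.\label{comm}
\end{gather}
None of the errors involves $W$. The error in $\uD u$ does not involve $m$, and those in $D\vt,\uD\vt$ involve neither $u$ nor $m$.
\end{lemma}

\begin{proof}
By \eqref{MS}, $-\frac12D\log\rho$ and $-\frac12\uD\log\rho$ equal $\kappa k^{-1}R(h\pm a/c+2H)$. Hence $Rh/k$, $Ra/k$, $RH/k$ and $RG/k$ are polynomials in $(x,w,u,m)$. The equations for $\vt$ follow by differentiating $e^\theta=R(G+H)/(1+cx)$, and \eqref{comm} follows from $[L,\uL]=(h-ca)L-(h+ca)\uL$.

Next let $\mathcal R=R\rho^{\e/2}$. The equations \eqref{MS} give
\[
(\uL+h-ca)L\log\mathcal R=(L+h+ca)\uL\log\mathcal R=KR^{-2}+\beta\cH^2+r,
\]
where $r$ is a constant linear combination of $\rho$ and $\bar\rho$. By \eqref{um},
\[
E:=kD\log\mathcal R=kz,\qquad\underline E:=-k\uD\log\mathcal R=k[\bar n(1-2w)+\e m].
\]
The wave equation for $\mathcal R$ therefore reads, exactly,
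\begin{equation}\label{E}
\begin{aligned}
\uD E&=-(\e\mathsf p+\mathsf q+\bar A)E+k^{-1}(1+y+R^2r/K),\\
D\underline E&=-(\mathsf p+\e\mathsf q-A)\underline E-k^{-1}(1+y+R^2r/K).
\end{aligned}
\end{equation}
Expanding gives the equations for $u$ and $\mathsf q$. Every error is a multiple of $x^2\rho$, $x^2\bar\rho$, $xD\log\cH$ or $x\uD\log\cH$, and so has the form \eqref{class} by \eqref{DH}.
\end{proof}

\begin{lemma}\label{lem:second}
We have
\begin{equation}\label{W}
\uD W\equiv(\mu-2\e^2w\mathsf q)W+S+\mathsf qM,
\end{equation}
where $\mu=-\bar n+(4+4\e-2\e\xi)w-3\e u$, $S=\e S_0+\xi^2S_1+yS_2$, and
\begin{align*}
S_0={}&u^3(8\xi+8w-3\e+6\e w-4\e\xi w)+u^2(4-6\xi-24w-4\xi w+3\e nw-12\e w^2)\\
&+uw(2+4\xi+10w+2\e w+4\e w^2)+(3-\xi)w^2+\e\bar nw^3,\\
S_1={}&u\bar P+2(1+x)w+\e w\big[12u^2-u(10+4w+\e w)+w(1+2\e w)\\
&\hspace{42mm}+\xi w(1-2\e w)-xw(3-4w+3\e w)\big],\\
S_2={}&u\bar P+2(1+x)w+\e w\big[12u^2P-u(10+2w-8\e w-4\e w^2)-wA-xw(4-2\e w)\big],\\
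M/\e={}&u^2(2\tau-\e+12\e nw-4\e^2uw)-uw(2n+2\e+8\e\xi+4\e nw)\\
&+2\xi w-\e(1-2\xi)w^2+\xi^2w(2-4w+\e w)+2ywP.
\end{align*}
For bounded $u,x,\bar\rho$, the errors in \eqref{first}, \eqref{Dq} and \eqref{W} are at most
\begin{equation}\label{err}
Cx(|\Delta|+\rho w)(1+|m|+|W|)+Cx^2\rho(|u|+|m|+|W|),
\end{equation}
where variables on which an error does not depend can be omitted.
\end{lemma}

\begin{proof}
Apply \eqref{comm} to $u$, insert \eqref{first}--\eqref{Dq}, and replace $Du$ by $W-\Phi$. With $D'=\tau\mathsf p\,\partial_w+(A+xP)x\partial_x$, this gives \eqref{W} with $\mu=N_u-\e\mathsf p-\bar A$ and
\begin{align*}
S&=-\mu\Phi+D'N+(\nu+\Phi_u)N-\e wz[(P+\xi A)\mathsf p-2(1-y)w(1-w)]+(x\bar P-\bar A)x\Phi_x,\\
M&=\e N+D'(\e wz)+\e wz(\Phi_u-\bar P+\xi\bar A)+2\e^2w\Phi-\tau\Phi_w.
\end{align*}
The stated formulas are the expansions of these polynomials.

The only error that gets differentiated is the one in $\uD u$. By \eqref{DH} it is a combination of $x(\Delta+2\rho w)$, $xw\Delta$, $x^2\rho$ and $x^2\Delta$. The coefficient of $u$ in $D(\Delta+2\rho w)$ is $-2\rho(1-\tau+2w)$, a multiple of $\rho w$. The derivative of this error therefore has the form \eqref{class}.

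Finally, the equations hold without error on all FLRW solutions. Thus $F_3=0$ when $w=u=m=W=0$, which gives \eqref{err}.
\end{proof}

\section{Barriers and bootstrap assumptions}\label{sec:boot}

\subsection{The barriers}

We first choose $\gamma,\lambda>0$ small in terms of $K$, and then choose $\rho_0,\alpha$ small. Define
\begin{gather*}
\eta=\sqrt{\rho_0}\,e^{-2t},\qquad\sigma=\tfrac12\vt-\tfrac14\log(\rho/\rho_0)-\tfrac34(1+K)t,\qquad f=\alpha Re^{(2\beta-1)t+\gamma\sigma+\eta},\\
\omega=\frac{1+2\xi}3,\qquad\frac1{\tilde f}=\frac1{\min(f,3/5)}+\omega,\qquad u_0=(2+\xi)\tilde f,\qquad w_0=\frac{\tilde f}{1+\tilde f},\\
b=6n+\Upsilon,\qquad Y=(1-3\delta)_+,\qquad B=1+\tfrac32\e(k-1),\qquad g=n^2w^3k^2/B,\\
\Psi=\Psi_0+\eta(xu+\lambda x^2w),\qquad\Psi_0=(bf+\e g)Y.
\end{gather*}
The linear mode of the introduction is
\begin{equation}\label{mode}
(w,u,m,W)=Re^{(2\beta-1)t}\,(1,\ 2+\xi,\ 2-\xi,\ b),
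\end{equation}
and its density is constant on each slice. It explains the terms containing $f$. The term $g$ makes the coefficient of $m$ positive at large velocities, so that no upper bound on $m$ is needed. The terms containing $\eta$ absorb the gravitational errors.

\subsection{Bootstrap assumptions}

We shall propagate the inequalities
\begin{equation}\label{boot}
\begin{gathered}
\rho k^2<2\eta^2,\qquad z>0,\\
|\Delta|<20\eta^2\vt,\qquad m>\e\bar nw^2,\qquad w>w_0,\qquad u>u_0,\qquad W>\Psi.
\end{gathered}
\end{equation}
On $\Gamma$, those in the second line are understood after division by $R$. By \eqref{first}, smooth solutions satisfy $(u,m,W,\Delta)/R=(2,2,6,0)\,w/R$ on $\Gamma$. So on $\Gamma$ the last inequality implies the whole second line.

The data \eqref{data} satisfy \eqref{boot}. Indeed, the initial values of $(w,u,m,W)/R$ depend smoothly on $(\alpha,\rho_0)$ up to $\rho_0=0$, where they are those of a test fluid on de Sitter space. They vanish for $\alpha=0$. By \eqref{mode} they equal
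\[
2\alpha\big[(1,2+\xi,2-\xi,b)+O(\alpha+\rho_0)\big].
\]
On the other hand, $f=\alpha R(1+o(1))$, and $|\Delta|\le2\rho_0\vt$ by \eqref{constr}.

Assume now that \eqref{boot} holds with weak inequalities for $t\le t_1$. Then \eqref{constr} gives $0<\bar\rho\le C\eta^2$ and $\ell=1+O(\eta^2)$. It follows that $|\Delta|\le C\eta^2w$, and that
\begin{equation}\label{Dsigma}
D\sigma=u+O(\eta^2x),\qquad\uD\sigma=nw+O(\eta^2x).
\end{equation}
Since $x\le c^{-1}+C\rho_0$ and $c^{-2}=(1+\e)/(1-\e)$, we also have
\begin{equation}\label{range}
\begin{gathered}
\xi\le x\le2\xi,\qquad x\le1+\tfrac98\e,\qquad\xi\le1-1.9\e,\qquad2\xi^2\le\Upsilon\le3\xi^2,\\
y\le1-c_0,\qquad\Upsilon\le2-c_0,\qquad P\ge0.898,\qquad\bar P\ge c_0,\qquad 0\le\delta\le n.
\end{gathered}
\end{equation}

\section{The main estimates}\label{sec:est}

We work under the weak form of \eqref{boot}. In the first two subsections we drop the gravitational errors and all terms with a factor $\gamma$ or $\eta$. They are restored in Section \ref{subsec:close}.

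\subsection{Estimates for $W$}

By \eqref{W},
\begin{equation}\label{WPsi}
\uD(W-\Psi_0)=(\mu-2\e^2w\mathsf q)(W-\Psi_0)+\mathcal S+m\mathcal M.
\end{equation}
For $\delta>\frac13$ we have $\mathcal S=S-nwM$ and $\mathcal M=M$. For $\delta\le\frac13$,
\begin{align*}
\mathcal M&=M+\e g_\vt Y+\e^2w(3z-2Y)(bf+\e g)\ \ge\ M+\e g_\vt Y,\\
\mathcal S&=S-nwM+bf\,\mathcal C+\e g\,\mathcal B.
\end{align*}
To describe $\mathcal B$ and $\mathcal C$, put
\[
b_1=\frac{xb'}b\le\xi,\qquad\hat\xi=\xi+(x-1)b_1=\frac{\Upsilon(4+\xi+2x)}b,\qquad\varsigma=\frac{3\e k}{2B}\le1.
\]
Then $g_\vt/g=3\tau/w+(1-\e^2w)(2-\varsigma)$, and
\begin{align*}
\mathcal B&=J-Y\big[nw\,g_\vt/g+2\xi(x\bar P-\bar A)/n\big],\qquad\mathcal C=J-Y\big[(\hat\xi-\bar n)\bar P+2\e w(1+b_1)\big],\\
J&:=(\mu+2\e^2nw^2)Y+3\e(N-\e nw^2z)\\
&\phantom{:}=-\bar n+(4-2\e n)w-4\e^2nw^2+3\e\Upsilon wP-3\delta w(2+2\e-\e\xi+\e^2nw)+6\delta^2.
\end{align*}

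\begin{lemma}\label{lem:M}
We have $\mathcal M\ge0.01\e^2w^2$.
\end{lemma}

\begin{proof}
Suppose first that $\delta\ge\frac13$. Since $\tau+2w\ge1$,
\[
M/\e\ge uw\big[\delta(12n-2-4\delta)-2n-\e(2+8\xi+4nw)\big]-\e w^2.
\]
The bracket is concave in $\delta$ and at least $0.079$ at $\delta=\frac13$ and at $\delta=n$. As $u\ge\frac53$, the claim follows.

Now let $\delta\le\frac13$. Using $6\e\xi uw\le2\xi w$, we get
\[
M/\e\ge u^2(1.8\tau+\tfrac{26}3\e nw)-n(2+4.03\e)uw-\e w^2.
\]
Write $g_\vt=n^2w^2k^2Z$. Since $w\ge(1-\tau)/2$ and $2-\varsigma=1+(1-1.5\e)/B$, we have
\[
BZ\ge3\tau+s(1-\tau),\qquad B^2Z\ge3\tau+0.978(1-\tau),\qquad Z\ge3\tau,
\]
where $s=0.489$ in general and $s=0.644$ if $k\le5$. Homogenizing with $1=Y+3\e u$ gives
\[
\mathcal M/\e-0.01\e w^2\ge1.8\tau u^2-(2+4.65\e-3\e wk^2Z)\,u\,nwY+0.932k^2Z(nwY)^2.
\]
It suffices to show that $3\e wk^2Z+2.59\sqrt Z\ge2+4.65\e$. Multiply by $B$. The right side is then at most $2+\e(0.25+4.4k)$, while
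\[
2.59B\sqrt Z\ge2.55+1.9\tau\ge2+\e(2.75+9.5\tau),\qquad3wk^2BZ\ge1.5sk^2+4.5-3s-4.5\tau.
\]
We are left with $1.5sk^2-4.4k+7-3s\ge0$. This holds for all $k$ when $s=0.644$, and for $k\ge5$ when $s=0.489$.
\end{proof}

\begin{lemma}\label{lem:B}
For $\delta\le\frac13$ we have $g\mathcal B\ge-n^2w^3(1+3nY)+0.3\e wg$.
\end{lemma}

\begin{proof}
The formula for $J$ and \eqref{range} give
\begin{gather*}
J-2nwY(1-\e^2w)\ge-\bar n\tau-2.21\e nw+6\xi\delta w-7\e\delta w+6\delta^2,\\
2\xi(x\bar P-\bar A)/n\le\xi\tau+4.45\e\xi w/n.
\end{gather*}
Moreover, $\tau(k-1)=w(2-\e^2w)/(k+1)$, so that
\[
3\tau(B-1)+w(1-\e^2w)\varsigma\ge\e w\Big(\frac{8.9}{k+1}+\frac{4.89k}{k+7/3}\Big)\ge4.7\e w.
\]
Using $\e\le\frac15$ and $6/(\e w)\ge59$, we obtain
\begin{align*}
\frac{\mathcal B+\tau B(1+3nY)}{\e w}&\ge4.7nY+59\delta^2+30\xi\delta-2.21n-4.45\xi/n-7\delta\\
&\ge(2.49-21.1\delta+59\delta^2)+\xi(2.49-4.45/n)\ge0.6-0.3.
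\end{align*}
Multiply by $\e wg$ and use $g\tau B=n^2w^3$.
\end{proof}

\begin{lemma}\label{lem:C}
Let $\delta\le\frac13$ and $w_1=(3+\frac23\xi)^{-1}$. If $w\ge w_1$, then $\mathcal C\ge c_0$. If $w<w_1$, then $f\le Cw$ and $bf\mathcal C\ge-\e\mathcal L$, where
\[
\mathcal L=\e^{-1}\Upsilon Y\bar P\,[u+2(1+x)w]+\tfrac52(1-\tfrac14\xi)(1-3w)u^2.
\]
\end{lemma}

\begin{proof}
Since $b_1\le\xi$,
\begin{gather*}
\mathcal C\ge Q+Y\big\{w[(2-5\e)\xi+3\e\Upsilon P]-\hat\xi\bar P\big\},\\
Q:=Q_0w-3Q_1\delta+6\delta^2,\qquad Q_0=1.4-0.16nw,\qquad Q_1=\bar n+0.2nw(1+0.2w).
\end{gather*}
By \eqref{range}, $\hat\xi\le(1+\frac98\e)\xi$ and $\hat\xi\le\frac34\Upsilon$. Also $(2-5\e)/(1+\frac98\e)\ge1.75-4.75\e$. Therefore
\begin{equation}\label{C}
\mathcal C\ge Q+Y\hat\xi\big[(1.75-1.16\e)w-\bar P\big].
\end{equation}

{\it The case $w\ge w_1$.} Here $\bar P\le(1+\frac23\xi+\e)w$, so $\mathcal C\ge Q-0.118\xi w$. Thus
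\[
\mathcal C\ge w(1.4-0.16w)(1-0.16\xi)-3\delta(1+0.221w)(1-0.79\xi)+6\delta^2.
\]
The ratio $8w(1.4-0.16w)/[3(1+0.221w)^2]$ is at least $1.03\min(1,3w)\ge1.03/(1+\frac29\xi)$. Since $(1-0.79\xi)^2(1+\frac29\xi)\le1-0.16\xi$, the discriminant in $\delta$ is uniformly negative.

{\it The case $w<w_1$.} The inequality $w\ge w_0$ forces $f<\frac35$, and gives
\[
f-w\le(1+\omega)fw,\qquad f-\frac u{2+\xi}\le f-\tilde f\le\frac{\omega fw}{1-w}.
\]
In particular $f\le Cw$. Using $\bar P\le1-w$ and $2+\xi\ge\frac13(4+\xi+2x)$, we find
\[
\Upsilon\bar P[u+2(1+x)w]\ge bf\hat\xi\big[\bar P-(1+\tfrac23\xi)w\big].
\]
As $1+\frac23\xi\le1.75-1.16\e$, by \eqref{C} it remains to prove $bfQ\ge-\frac52\e(1-\frac14\xi)(1-3w)u^2$. We have $\e u^2\ge5\delta^2$ and $f\le w/(1-(1+\omega)w)$. So it is enough to verify the discriminant condition
\[
9Q_1^2\le Q_0\big[24w+50b^{-1}(1-\tfrac14\xi)(1-3w)(1-(1+\omega)w)\big],\qquad w\le\tfrac13.
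\]
For $\xi=0$, the right side exceeds the left by at least $2.666-22.15w+46.4w^2>0$. For general $\xi$, the left side is multiplied by at most $(1-0.85\xi)^2$, and the right side by at least
\[
\frac{(1-0.04\xi)(1-0.25\xi)(1-0.4\xi)}{1+\xi+\xi^2/2}.
\]
This is the larger factor, because $(1-0.85\xi)^2(1+\xi+\xi^2/2)\le1-0.7\xi$.
\end{proof}

Let $\chi$ be the indicator function of $\{w\le\frac13,\ \delta\le\frac13\}$. The following elementary inequality is proved in Appendix \ref{app:poly}.

\begin{lemma}\label{lem:poly}
For $0\le w\le0.506$ and in the range \eqref{range},
\[
\mathcal F:=\e^{-1}(S-nwM)-n^2w^3(1+3nY)-\chi\mathcal L\ \ge\ c_0(u^2+w^2).
\]
\end{lemma}

Combining the last three lemmas, we obtain
\begin{equation}\label{Spos}
\mathcal S\ge c_0\big[u^2+w^2+\mathbf 1_{\{\delta\le1/3\}}\,w(f+g)\big].
\end{equation}

\subsection{Estimates for $u,w$}

\begin{lemma}\label{lem:uw}
Where $u=u_0$, we have $D(u-u_0)\ge0.1u^2$. Where $w=w_0$, we have $D(w-w_0)\ge\tau(u-u_0)+c_0w^2$. At $f=\frac35$ this holds for both one-sided derivatives.
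\end{lemma}

\begin{proof}
On both sides of $f=\frac35$,
\[
D\tilde f\le\tilde f(1-\omega\tilde f)(A+2\xi P)-\tfrac23\tilde f^2D\xi,\qquad D\xi=\xi A+yP.
\]
Let $u=u_0$. Then $u\le\min(1+\xi/6,\frac98)$, so $Y\ge0.325$. Also $Du\ge b\tilde f(1+\omega\tilde f)Y-\Phi$. The terms linear in $\tilde f$ cancel in $D(u-u_0)$, which leaves
\begin{align*}
D(u-u_0)\ge{}&u^2\Big[2+3\e-4\e u-\frac{3\e b}{2+\xi}+\frac{b\omega Y}{(2+\xi)^2}+P\,\frac{1+6\xi+6\xi^2}{3(2+\xi)}\Big]\\
&+\e\big(w^2+2u^2w-\tfrac94uw\big).
\end{align*}
The last line is at least $-\e u^2(\frac98-u)^2$, and $4u+(\frac98-u)^2\le4.02+\frac23\xi$. Furthermore,
\[
\tfrac32(2+\xi)^2\le b\le(2+\xi)(3+2\xi),\qquad\frac{1+6\xi+6\xi^2}{3(2+\xi)}\ge\frac16+\frac{11}{12}\xi.
\]
Altogether $D(u-u_0)\ge(0.3-0.2\xi)u^2$.

Let $w=w_0$. Then $w\le\frac13$ and $u_0=(2+\xi)w/(1-w)$. Hence
\[
Dw\ge\tau(u-u_0)+\frac{w(1-2w)(1+2\xi+\bar nw)}{1-w},\qquad Dw_0\le w(1-2w+\tfrac23\bar nw)(1+2\xi)A.
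\]
Now use $(1-w)A\le1-0.8w\le\frac{11}5(1-2w)$. The claim reduces to
\[
0.8+\frac{\bar n}{1+2\xi}-\frac{22}{15}\bar n\ \ge\ \frac13-\frac{23}{15}\xi+2\xi^2\ \ge\ c_0.\qedhere
\]
\end{proof}

\subsection{Closing the bootstrap argument}\label{subsec:close}

\begin{proposition}\label{prop:inv}
The inequalities \eqref{boot} hold on $[0,T)\times\{R\le1\}$.
\end{proposition}

\begin{proof}
Suppose that $t_1>0$ is the first time at which one of them fails. Since $\cH>1$, all future directed causal vectors at $R=1$ point outwards. Backward sound rays therefore stay in $\{R\le1\}$.

{\it The inequality for $W$.} We restore the omitted terms in \eqref{WPsi}. By \eqref{Dsigma}, the factor $e^{\gamma\sigma+\eta}$ in $f$ contributes $-\gamma nwbfY$ and a nonnegative term. For small $\gamma$ this is absorbed by \eqref{Spos}. The term $\eta(xu+\lambda x^2w)$ adds to $\mathcal S$ the quantity
\[
\eta x\big[xu+(2-\Upsilon)w+O(\lambda w)+O(u^2+w^2)\big],
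\]
and adds $\lambda\eta x^2\tau+O(\eta xw)$ to $\mathcal M$. By \eqref{Spos} and Lemma \ref{lem:M}, for small $\lambda$ and then small $\rho_0$, the total source is at least
\[
c_0\big[u^2+w^2+\mathbf 1_{\{\delta\le1/3\}}w(f+g)+\eta(xw+x^2u)+(w^2+\eta x^2)m\big].
\]
To bound the gravitational errors, use \eqref{err}, \eqref{Dsigma} and $f+g\le Cw(1+f+g)$. They are at most
\[
C\eta^2\big[xw+x^2u+\mathbf 1_{\{\delta\le1/3\}}w(f+g)+(xw+x^2)m+x(W-\Psi)\big].
\]
All but the last term are absorbed. On the compact region $t\le t_1$ we have $\mu-2\e^2w\mathsf q-\uD\log R=O(R)$. Thus, almost everywhere on each incoming ray,
\[
\uL\frac{W-\Psi}R\ge-C_{t_1}\frac{W-\Psi}R.
\]
So $(W-\Psi)/R>0$ at time $t_1$, including on $\Gamma$. On $\Gamma$ we also have $z=1$ and $\partial_t\log\rho=-3(1+K)H\le-5$. Hence no inequality fails on $\Gamma$.

{\it The remaining inequalities.} Suppose that one of them becomes an equality at a point with $R>0$. We show that it fails slightly earlier on a ray through that point, a contradiction.

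For $u$ and $w$ we use Lemma \ref{lem:uw}. The factor $e^{\gamma\sigma}$ adds at most $\gamma u\tilde f$ to $D\tilde f$, which that lemma absorbs. The factor $e^\eta$ lowers the bound for $D\tilde f$ by $c_0\eta x\tilde f$, which absorbs the errors $O(\eta^2x\tilde f)$.

If $z=0$, then $\uD E>0$ by \eqref{E}.

For $m$, note that $k\underline E-\bar n=\e k^2(m-\e\bar nw^2)$. Where this vanishes, \eqref{E} gives
\[
D(k\underline E-\bar n)\equiv\e w(1-y+\bar nz).
\]
The error does not depend on $u,m,W$ and vanishes on FLRW. It is therefore $O(\eta^2xw)$, and the derivative is positive.

For the density, \eqref{um} and \eqref{first} give $D\log(\rho k^2\eta^{-2})\le-xP+C\eta^2x<0$.

Finally, if $|\Delta|=20\eta^2\vt$, then \eqref{DH} and $w\le\vt$ give
\[
D(20\eta^2\vt-|\Delta|)\ge20\eta^2(u+\vt)-2\eta^2(2u+4w)>0.\qedhere
\]
\end{proof}

\section{Behavior of solutions at the final time}\label{sec:blow}

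\subsection{Formation of a vacuum point}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
{\it Step 1: the lifespan.} On $\Gamma$ we have $\operatorname{div}U=3H$ and $H=\cH+w/(\kappa R)$. By Proposition \ref{prop:inv}, $w/R\ge f/R$ there. Hence
\begin{equation}\label{ode}
\partial_t\sigma=\tfrac34(1+K)(H-1)\ge\tfrac32c\,\frac wR\ge\alpha e^{(3K-2)t+\gamma\sigma}\qquad\text{on }\Gamma.
\end{equation}
As $\sigma(0,0)=0$, this proves \eqref{life}. In particular $T<\infty$. From now on constants may depend on the solution.

{\it Step 2: bounds away from the centre.} The variables $u,w,x$ are bounded, and $\vt,m,W\ge0$. The equations give
\[
\uD\vt\le C,\qquad\uD\sigma\le C,\qquad Dm\le C(1+m),\qquad\uD W\le C(1+m)(1+W).
\]
Both families of rays have bounded coordinate speed, and $Dt,\uD t\ge c_0R$. Starting in $\{R\ge R_1\}$, we can thus follow a ray backwards for a fixed time without leaving $\{R\ge R_1/2\}$. Integrating bounds first $\vt,\sigma,m$ and then $W$ on every set $\{R\ge R_1\}$. This gives the asserted $C^1$ bounds.

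If $\sigma\to\infty$ along $\Gamma$, then \eqref{cav} follows from the definition of $\sigma$ and \eqref{ode}. Suppose instead that the increasing function $\sigma|_\Gamma$ has a finite limit. We will show that the solution extends beyond $T$.

{\it Step 3: smallness near $(T,0)$.} Let $\mathcal P$ be the union of the incoming rays that reach $\Gamma$ before time $T$. It is bounded by a limiting ray $\underline\gamma$, and $R\le C(T-t)$ on $\mathcal P\cup\underline\gamma$. Let the outgoing and incoming rays through a point of $\mathcal P$ meet $\Gamma$ at the times $t_-$ and $t_+$. Since $D(\vt-\sigma)\le Cx$ and $\uD\sigma\ge-Cx$, at that point
\[
\vt\le\sigma(t_+,0)-\sigma(t_-,0)+C(t_+-t_-).
\]
Thus $\vt\to0$ uniformly on $\mathcal P\cup\underline\gamma$ as $t\to T$.

Put $v=u+\vt/2$. Since $m\ge0$ and $\e wz<\frac12$, the equations \eqref{first} give
\begin{equation}\label{v}
\uD v\le-\e u^2+C(w+x),\qquad\text{and}\qquad\uD v\le Cx\quad\text{if }v+x\le\delta_0,
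\end{equation}
for a small constant $\delta_0$. Along a ray in $\mathcal P\cup\underline\gamma$, the parameter of $\uD$ grows at least like $c_0\int dt/(T-t)$. The first inequality therefore shows that $v\to0$ uniformly on $\mathcal P\cup\underline\gamma$.

Choose $t_2$ close to $T$ and a segment $\{t=t_2,\ R\le R_2\}$, extending slightly beyond $\underline\gamma$, on which $v+x\le\delta_0/2$. Let $\mathcal U$ be the region swept out by the incoming rays from this segment. By the second inequality in \eqref{v}, $v+x\le\delta_0$ on $\mathcal U$. Backward rays of either family stay in $\mathcal U$ until they reach $\Gamma$ or $\{t=t_2\}$.

{\it Step 4: regularity.} Let $F=u+w+\lambda'm$, where $\lambda'>0$ is small and fixed before $\delta_0$. On $\mathcal U$, Lemmas \ref{lem:first} and \ref{lem:second} give
\begin{equation}\label{FW}
DF\le W+C\delta_0F,\qquad\uD W\le-W+C(u+w+x)(W+F).
\end{equation}
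Also, $D\log R$ and $-\uD\log R$ both equal $1+O(w+x)$. For $t'<T$, the first inequality gives
\[
\sup R^{-3/4}F\le C\sup R^{-3/4}W+C_{t_2},
\]
with suprema over $\mathcal U\cap\{t\le t'\}$. The second gives
\[
\uD(R^{-3/4}W)\le-\tfrac15R^{-3/4}W+C\delta_0R^{-3/4}F.
\]
For small $\delta_0$ we conclude that $F+W\le CR^{3/4}$ on $\mathcal U$. Then $\uD(W/R)\le CR^{1/2}$, which is integrable along incoming rays. Hence $W\le CR$, and $F\le CR$ by \eqref{FW}.

Consequently $\theta/R$ and the first derivatives of $\theta$ and $\log\rho$ are bounded on $\mathcal U$. The ray speeds are then Lipschitz in $R$, so the outer boundary of $\mathcal U$ stays a positive distance from $\underline\gamma$. Thus $\mathcal U$ contains all points near $(T,0)$ with $t<T$. Together with Step 2, this bounds the fluid variables in $C^1$ on the whole ball. By Appendix \ref{app:wp} the solution extends beyond $T$, a contradiction.
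\end{proof}

\subsection{The data on the torus}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose an FLRW slice so late that its density $\rho_0$ is admissible in Theorem \ref{thm:loc} and it contains a Euclidean ball of radius $4$. On this ball put
\[
\kappa\theta=2\alpha R\,\varphi_1(R),\qquad\rho=\rho_0(1+\alpha'\varphi_2(R)).
\]
Here $\varphi_1$ is a cutoff equal to $1$ on $[0,2]$ and supported in $[0,3)$, and $\varphi_2\ge0$ is a nonzero bump supported in $(2,3)$. Solve \eqref{constr} for $\bar\rho$. At $\alpha=\alpha'=0$ we have $\partial_{\alpha'}\bar\rho(3)>0$. The implicit function theorem gives $\alpha'=O(\alpha)$ with $\bar\rho(3)=\rho_0$.

The resulting data agree with FLRW for $R\ge3$, so they extend to $\mathbb T^3$. They are irrotational and converge to FLRW in $C^\infty$ as $\alpha\to0$. By Cauchy stability their developments contain Cauchy slices whose data $\mathcal D_\alpha$ converge to those of the prescribed FLRW slice.

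The solution on $[0,T)\times\{R<1\}$ is a future globally hyperbolic development of the unit ball, so it embeds in the maximal development. The centre $\Gamma$ is a geodesic flow line with proper time $t$. By \eqref{cav} it cannot be extended to $t=T<\infty$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:poly}}\label{app:poly}

{\it Expansion in $\xi$.} Write $\tau_0=1-2w$. Substituting the formulas of Lemma \ref{lem:second} gives, for $u\le\frac53$,
\begin{equation}\label{exp}
\mathcal F\ge\mathcal A_0+\e\mathcal A_1+2n\e^2w^2u^2(2u-w)-\tfrac52\chi(1-3w)u^2+\xi\mathcal T_1+\xi^2\mathcal T_2,
\end{equation}
where
\begin{align*}
\mathcal A_0&=8wu(1-u)^2+\tau_0[(4-2w)u^2-6uw]+3w^2-4w^3,\\
\mathcal A_1&=-3\tau_0u^3+(4w-24w^2)u^2+(4w^2+17w^3)u+2w^3,\\
\mathcal T_1&=(8-4\e w)u^3-(6+6w-4w^2-4\e w+24\e w^2)u^2+(4+4w+10\e w+8\e w^2)uw\\
&\quad-(3+11.4w)w^2+\tfrac58\chi(1-3w)u^2,\\
\mathcal T_2&=\xi^{-2}\Upsilon\,\mathcal G-12\e w^2u^2+2uw^2-(2+10.4w)w^2-3\xi w^3,\\
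\mathcal G&=\e^{-1}\big\{u\bar P+2(1+x)w-\chi Y\bar P[u+2(1+x)w]\big\}+w\big[10.7u^2-(10+4.2w)u-(3+6x)w\big].
\end{align*}
Here $\mathcal G$ is a common lower bound for the contributions of $S_1$ and $S_2$, each taken together with the corresponding one of the last two terms of $M$. For $u\ge\frac53$, \eqref{exp} holds with $17w^3$ replaced by $8w^3$. The third term in \eqref{exp} is at least $-0.001w^2$, and is nonnegative for $u\ge1$.

{\it The coefficient $\mathcal T_2$.} We have $\xi^{-2}\Upsilon=(2-\e)/(1-2\e)$. This is at least $2$, and its product with $2/\e-5$ is at least $15$. If $\chi=1$, then $\bar P\ge\tau_0$ gives
\[
\mathcal G\ge\big[(3+4.7w)u^2-(4+16.2w)uw+5w^2\big]+(4/\e-10)w^2+12xw^2.
\]
If $\chi=0$, then $\bar P\ge\e wP$ gives
\[
\mathcal G\ge w\big[10.7u^2-11.3u+3.48\big]+(2/\e-5)w+6xw.
\]
Both square brackets are nonnegative. Hence
\begin{align*}
\mathcal T_2&\ge(6+8.6w)u^2-(8+30.4w)uw+34.5w^2\ge5u^2+13w^2&&\text{if }\chi=1,\\
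\mathcal T_2&\ge w(20.18u^2-22.6u+18.28)\ge11.9w&&\text{if }\chi=0.
\end{align*}

{\it The coefficient $\mathcal T_1$.} We claim that
\[
\mathcal T_1\ge(u-1)\big[(6-\tfrac58\chi)u^2+(3+11.4w)w^2\big].
\]
If $\chi=0$, the difference of the two sides is $u$ times
\[
(2-4\e w)u^2-(6-4w-4\e+24\e w)uw+(4+w-11.4w^2+10\e w+8\e w^2)w.
\]
This is affine in $\e$, and its discriminant in $u$ is nonpositive for $\e=0$ and $\e=\frac15$. If $\chi=1$, the difference is at least $u(2.35u^2-7.9uw+3w)\ge0$.

It follows that $\xi\mathcal T_1+\xi^2\mathcal T_2\ge0$ for $u\ge1$. For $u\le1$, minimizing in $\xi$ gives
\begin{equation}\label{loss}
\xi\mathcal T_1+\xi^2\mathcal T_2\ge-(1-u)^2\cdot\begin{cases}1.45u^2+0.9w^2,&w\le\frac13,\\3.4u^2+1.62w^3,&w>\frac13.\end{cases}
\end{equation}
Put $c_1=-\mathcal A_1|_{u=1}=3-10w+20w^2-19w^3\ge0.59$. For $u\le1$,
\[
\mathcal A_1+c_1u^3\ge4wu^2(1-u)(1-4w+10w^2)\ge0,
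\]
so $\e\mathcal A_1\ge-c_1u^3/5$ there. In the first three cases below we bound $\mathcal F'=\mathcal F+0.001w^2$.

{\it Case 1: $u\le1$, $w\le\frac13$.} By \eqref{loss} and $w^3\le w^2/3$,
\begin{align*}
\mathcal F'\ge{}&u^2(0.05+2.3u-1.45u^2)-uw(18.5u-2-10u^2)+w^2\big(\tfrac{23}{30}+13.8u+3.1u^2-\tfrac{41}{15}u^3\big)\\
\ge{}&0.05(1-u)u^2+\tfrac1{30}w^2+u\big[(2.35-1.45u)u^2-(12.5-5.5u)uw+(17-2.1u)w^2\big].
\end{align*}
The two lines differ by $\frac12uw(3u-2)^2+\frac1{15}w^2(1-u)(11-37u+41u^2)\ge0$. The last bracket is uniformly positive definite, since its discriminant is $-(3.55+19.16u-18.07u^2)$.

{\it Case 2: $u\le1$, $w>\frac13$.} Let $\bar u=1-u$. Using $u\bar u\le\frac9{16}\bar u+\frac1{16}u$ in \eqref{loss}, we obtain
\begin{align*}
\mathcal F'\ge{}&(3w^2-5.62w^3)\bar u^3+(2w+21w^2-13.62w^3-1.92)u\bar u^2\\
&+(3.78-22w+37w^2-12w^3)u^2\bar u+(3.4-14w+15w^2-0.2w^3)u^3.
\end{align*}
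On $[\frac13,0.506]$ the four coefficients are at least $0.03$, $0.4$, $0.08$ and $0.1$.

{\it Case 3: $1\le u\le\frac53$.} Here $\mathcal A_1\le(0.024-c_1)u^2<0$, so we may take $\e=\frac15$. With $d=u-1$,
\begin{align*}
\mathcal A_0+\tfrac15\mathcal A_1={}&(3.4-14w+15w^2-0.2w^3)+(6.2-20.8w+11.2w^2+3.4w^3)d\\
&+(2.2+2.4w-0.8w^2)d^2+(9.2w-0.6)d^3.
\end{align*}
For $w\ge\frac13$ this is at least $0.107-1.02d+2.9d^2\ge0.01$. For $w\le\frac13$, subtracting $\frac52(1-3w)u^2$ leaves at least $0.18+0.44d-0.3d^2-0.6d^3\ge0.16$.

{\it Case 4: $u\ge\frac53$.} Now $\mathcal T_1\ge3u^2$. By convexity and $u\ge5\delta$, we have $(u-1)^2/u\ge\frac4{15}+3.2(\delta-\frac13)_+$. Also $\e(24w^2-4w)\le1.63w$. If $\tau_0<0$, these bounds give $\mathcal F/u^2\ge0.5w-0.04>0$. If $\tau_0\ge0$, they give
\[
\mathcal F/u^2\ge0.5w+\tau_0(4-5.6w-3\delta)+25w(\delta-\tfrac13)_++3\xi-\tfrac52\chi(1-3w).
\]
For $\delta\le\frac13$ this is at least $0.5-3.6w+11.2w^2>0$ when $w\le\frac13$, and at least $0.5w$ otherwise. For $\delta>\frac13$ and $w\ge0.1$ it increases with $\delta$ and is at least $0.5w$. For $\delta>\frac13$ and $w\le0.1$ it is at least $\tau_0(1-5.6w)>0$, because $\delta\le n$. \qed

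\section{Remarks on local existence and continuation}\label{app:wp}

We consider smooth solutions \eqref{PG} on the closed unit ball with $\rho,\bar\rho>0$. Given data, extend $\rho,\theta$ to a slightly larger ball, solve \eqref{constr}, and take the spherically symmetric development provided by \cite{CB,CBG}. The relation $e^\theta=R(G+H)/(1+cx)$ defines a smooth radial unit timelike field, whose orthogonal hypersurfaces are the flat slices. This gives a solution \eqref{PG} for a short time. It is independent of the extension, since $\{R=1\}$ is a spacelike outflow boundary.

Let $\mathbf x$ be Cartesian coordinates, $\mathbf j=j\mathbf x/R$, and $V=(\log\rho,\ \mathbf x\sinh\theta/R)$. In Section \ref{sec:blow} we used the following criterion: {\it if $T<\infty$, \eqref{boot} holds, and $V$ is bounded in $C^1$, then the solution extends beyond $T$.}

To prove it, write \eqref{constr} as
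\[
\bar\rho(\mathbf x)=3\int_0^1s^2e(s\mathbf x)\,ds,\qquad\operatorname{div}(\bar\rho\,\mathbf x)=3e,\qquad\nabla\log\ell=-\frac{\mathbf j}{2\cH}.
\]
Here $e$ is a smooth function of $(\mathbf x,V,\bar\rho)$ with $\partial e/\partial\bar\rho=O(\rho_0)$. The averaging operator has norm at most $2$ on derivatives of any order, both in $L^2$ and in $L^\infty$. Hence $\bar\rho$ is Lipschitz. Moser's inequalities and induction on $i$ then give
\[
\|\bar\rho\|_{H^i}+\|e\|_{H^i}\le C_i(1+\|V\|_{H^i}).
\]
The same bound holds for $\|\ell\|_{H^{i+1}}$. It also holds for $\|\bar\rho\,\mathbf x\|_{H^{i+1}}$, by elliptic regularity, since $\bar\rho\,\mathbf x$ is the gradient of a radial function. The lapse, the shift, $\nabla\ell$ and the expansion tensor $\nabla(\cH\mathbf x)-\frac12\mathbf x\otimes\mathbf j$ are therefore bounded, and satisfy this estimate in $H^i$.

In the frame normal to the slices, the Euler equations form a symmetric hyperbolic system for $V$ whose coefficients involve only $V$ and these quantities. The boundary flux at $R=1$ has the favorable sign. The usual energy estimate is thus linear in $1+\|V\|_{H^i}^2$ and bounds every Sobolev norm on $[0,T)$. The solution has smooth data at $t=T$ with $\rho,\bar\rho>0$, and local existence continues it.

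\end{document}
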